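# Infinitely many closed geodesics on every closed manifold with finite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian or reversible Finsler metric on a closed manifold of dimension at least two with finite fundamental group has infinitely many geometrically distinct closed geodesics. No non-degeneracy or curvature assumption is made. The proof uses the lacunarity of the equivariant cohomology of the free loop space, together with Smith theory.

## 1. Introduction

It is a classical question whether every closed simply connected Riemannian manifold of dimension at least two has infinitely many closed geodesics. We answer it.

**Theorem.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge2$ with finite fundamental group. Every Riemannian metric on $M$, and more generally every reversible Finsler metric, has infinitely many closed geodesics with pairwise distinct images.*

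Reversibility cannot be dropped, by Katok's examples [Zi]. We make no claim about infinite fundamental groups.

### Best previous results

- Gromoll–Meyer [GM] and Vigué-Poirrier–Sullivan [VS] settled the simply connected manifolds whose rational cohomology ring needs at least two generators. A preprint of Ndombol [Nd] announces the analogue over any field.
- Rademacher [Ra2] proved the statement for generic Riemannian metrics.
- The Riemannian two-sphere is due to Bangert [Ba], with Franks [Fr] or Hingston [Hi]. The reversible Finsler two-sphere is due to De Philippis, Marini, Mazzucchelli and Suhr [DMMS].
- In September 2026, OpenAI [OAI] treated all Riemannian metrics on the standard spheres.
- In October 2026, Chen, Deng and Zhang [CDZ] extended this to all Riemannian metrics on the standard $\mathbb CP^m$, $\mathbb HP^m$ and $\mathbb OP^2$.

The last two proofs work modulo 2 and use the symmetric metric to compute the topology of the loop space.

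### What is new

The theorem covers all the remaining manifolds with finite fundamental group. These include every exotic sphere, every simply connected rational homology sphere, and every simply connected rational cohomology projective space. For reversible Finsler metrics it is, to my knowledge, new even on the standard $S^n$ for every $n\ge3$. No result of [OAI], [CDZ] or [Nd] is used.

### Method and credits

The proof shares one ingredient with the parity argument of Abreu and Macarini [AM]. The equivariant homology in their setting is *lacunary*: it lives in one parity. If all closed orbits have that parity, the Morse inequalities become equalities, and orbits can be counted exactly against Betti numbers.

We use lacunarity without assuming anything about the geodesics. It lets us define a *lacunary defect* $f(t)$ of the sublevel of length $t$, which satisfies $f(pt)\ge f(t)$ for a suitable prime $p$. If there are finitely many closed geodesics, then $f$ is bounded, hence constant on arbitrarily long intervals. On these intervals an exact count is again possible, and a geodesic and its reverse contribute separately. This contradicts the way reversal acts on the cohomology of the loop space.

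Propagating a maximum by a Smith inequality is an idea of Çineli–Ginzburg–Gürel [CGG], building on Shelukhin [Sh]. It is used for $p=2$, with a different invariant, in [OAI] and [CDZ].

The uniform filling estimate of Section 4 and its cut-and-join mechanism appear modulo 2 in [OAI] and, for based loops, in [CDZ]. They rest on ideas from [GH], [HR], [NR] and [BMW]; see also [COS]. We need the estimate at odd primes and on more general manifolds, so we prove it in full.

The main new steps are Propositions 5.2 and 6.1 and the signature count in Section 7.

## 2. Reduction and standard facts

Images of closed geodesics correspond to pairs of mutually reverse periodic orbits of the geodesic flow. A periodic orbit has finitely many lifts to a finite cover, so we may pass to the universal cover. The case $n=2$ is [DMMS]. We therefore assume the following and seek a contradiction.

> $M$ is simply connected, $n\ge3$, and up to reversal and choice of starting point there are only finitely many prime closed geodesics $c_i$.

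Let $\Lambda=H^1(\mathbb R/\mathbb Z,M)$, with length $\ell$ and energy $E=\int|\dot\gamma|^2$. Put $\Lambda^t=\{E<t^2\}$ for $t>0$. The circle $\mathbb T$ acts by rotating loops, and $\sigma\gamma(\tau)=\gamma(-\tau)$ is reversal. Both preserve $E$.

The nonconstant critical points of $E$ form the circles $\mathbb Tc_i^k$, $k\in\mathbb Z\setminus\{0\}$. These circles are distinct, because $c(-\tau)=c(\tau+\theta)$ would force $\dot c(\theta/2)=0$. Call a circle *positive* or *negative* according to the sign of $k$. Reversal exchanges the two kinds.

Let $\Sigma$ be the set of lengths of closed geodesics. Call $t>0$ *regular* if $t\notin\Sigma$. A *crossing* is a pair $s<t$ of regular numbers with at most one point of $\Sigma$ between them.

We use the following standard facts, valid over any field. See [GM], and [Ma], [Ra1], [BL] for Finsler metrics.

**(M1)** For all large $N$, the set $\Lambda^t$ deformation retracts $\mathbb Z/N$-equivariantly onto a finite-dimensional manifold of broken geodesics. For small $t$ it retracts onto $M$.

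**(M2)** Let $s<t$ be a crossing. Let $\lambda$ be the point of $\Sigma$ in $(s,t)$, or any point of $(s,t)$ if there is none. Let $\Gamma_+$ and $\Gamma_-$ be the unions of the positive and negative critical circles of length $\lambda$. Inclusions induce isomorphisms
$$H^*(\Lambda^t,\Lambda^s)\cong H^*(\Lambda^t,\Lambda^\lambda)\cong H^*(\Lambda^\lambda\cup\Gamma_+,\Lambda^\lambda)\oplus H^*(\Lambda^\lambda\cup\Gamma_-,\Lambda^\lambda).$$
The inclusions are $\mathbb T$-equivariant, so the same holds for Borel cohomology $H^*_{\mathbb T}$. We write $\pi$ for the projection onto the first summand.

**(M3)** The total dimension of $H^*(\Lambda^t,\Lambda^s)$ is bounded over all crossings.

The characteristic plays no role in (M3). Near a critical circle the local pair is the mapping torus of the local pair in a slice. The Wang sequence bounds its cohomology by twice that of the slice. By [GM], the latter takes finitely many values up to a degree shift.

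Finally, the Gromoll–Meyer theorem shows that the rational Betti numbers of $\Lambda$ are bounded. By [VS],
$$H^*(M;\mathbb Q)=\mathbb Q[x]/(x^{h+1}),\qquad |x|=d\ge2,\qquad n=dh,$$
with $h=1$ if $d$ is odd. Put $D=d(h+1)-2$ if $d$ is even, and $D=n-1$ if $d$ is odd.

**Choice of the prime.** If $n\ge4$, fix an odd prime $p\nmid h+1$ with $H^*(M;\mathbb F_p)=\mathbb F_p[x]/(x^{h+1})$. Every sufficiently large prime qualifies. If $n=3$, then $M$ is a homotopy sphere and we take $p=2$. Coefficients are $\mathbb F=\mathbb F_p$ unless stated otherwise.

For a graded space $V$ we write
$$V^A=\bigoplus_{m\equiv n-1\ (2)}V^m,\qquad V^B=\bigoplus_{m\equiv n\ (2)}V^m.$$
Let $\mathbb F[\sigma]$ be the group algebra of $\{1,\sigma\}$. For $p$ odd, the *signature* of a finite-dimensional $\mathbb F[\sigma]$-module $V$ is the integer
$$\operatorname{sg}V=\dim\ker(\sigma-1)-\dim\ker(\sigma+1).$$
It is additive in exact sequences and vanishes on free modules.

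## 3. Topology of the loop spaces

**Lemma 3.1.**

(a) *The reduced cohomology of $\Lambda$ is one-dimensional in the degrees $jD+id$ and $jD+id-1$, for $j\ge0$ and $1\le i\le h$. It vanishes in all other degrees.*

(b) *(Lacunarity.) The forgetful map $H^A_{\mathbb T}(\Lambda)\to H^A(\Lambda)$ is onto.*

(c) *If $n\ge4$ and $m=jD+d$ with $j\ge0$, then $\operatorname{sg}H^m(\Lambda)\ne\operatorname{sg}H^{m+1}(\Lambda)$.*

*Proof.* We first work over $\mathbb Q$, in the Sullivan model of $\Lambda$ [VS]. The circle action gives an operator $\Delta$ of degree $-1$. In the model it is the derivation with $\Delta v=\bar v$ and $\Delta\bar v=0$ [VB].

For $d$ odd the model is $(\bigwedge(x,\bar x),0)$. The reduced cohomology has basis $\beta_{1j}=x\bar x^j$ and $\alpha_{1j}=\bar x^{j+1}=\Delta\beta_{1j}$.

For $d$ even the model is $\bigwedge(x,y,\bar x,\bar y)$, with differential $y\mapsto x^{h+1}$ and $\bar y\mapsto-(h+1)x^h\bar x$. The reduced cohomology has basis
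$$\alpha_{ij}=x^{i-1}\bar x\bar y^j,\qquad \beta_{ij}=x^{i-1}\big(x\bar y^j+j(h+1)y\bar x\bar y^{j-1}\big),$$
and $\Delta\beta_{ij}=(i+j(h+1))\alpha_{ij}$.

In both cases $|\beta_{ij}|=jD+id$, and $\Delta$ is injective on $\tilde H^B(\Lambda;\mathbb Q)$.

(a) Put $H=H^*(M)$. The Eilenberg–Moore spectral sequence converges from $\operatorname{Tor}^{H\otimes H}(H,H)$ to $H^*(\Lambda)$. For $d$ odd, this Tor is $H$ tensored with a divided power algebra on $\bar x$. For $d$ even, it is computed by the periodic complex with maps $0$ and $(h+1)x^h$. In both cases it has the same graded dimension as $H^*(\Lambda;\mathbb Q)$.

So the mod $p$ Betti numbers are at most the rational ones, and hence equal to them. This proves (a) and shows that $H^*(\Lambda;\mathbb Z_{(p)})$ is torsion-free.

(b) Let $*$ be a constant loop. The Serre spectral sequence for $H^*_{\mathbb T}(\Lambda,*;\mathbb Z_{(p)})$ has $E_2=\tilde H^*(\Lambda;\mathbb Z_{(p)})[u]$, with $|u|=2$ and $d_2=\pm u\Delta$. By torsion-freeness, $d_2$ is injective on the $B$-part. Therefore
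$$H^B_{\mathbb T}(\Lambda,*;\mathbb Z_{(p)})=0.$$
By the Gysin sequence, every class in $\tilde H^A(\Lambda;\mathbb Z_{(p)})$ has an equivariant lift. Reduction mod $p$ is onto, again by torsion-freeness. The unit also lifts. This proves (b).

(c) Signatures can be computed over $\mathbb Q$, since $H^*(\Lambda;\mathbb Z_{(p)})$ is free and splits into eigenspaces of $\sigma$. We have $\operatorname{sg}H^m=\pm1$.

If $h=1$, then $D\ge4$. So by (a), $H^{m+1}=0$ unless $d=2$ and $h\ge2$. In that case $H^m$ is spanned by $\beta_{1j}$ and $H^{m+1}$ by $\Delta(x\beta_{1j})$. Reversal anticommutes with $\Delta$. It fixes $x$, which is pulled back by evaluation at $0$. Hence the two signatures are opposite. ∎

Let $P(y,z)$ be the space of $H^1$ paths from $y$ to $z$. Fix points $o\ne o'$ and put
$$\Omega=P(o,o),\quad\Omega'=P(o',o'),\quad X=P(o,o'),\quad Y=P(o',o).$$
We identify their homologies by concatenating with a fixed path. Put $\nu=n-1$ if $h=1$, and $\nu=D$ if $h\ge2$.

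**Lemma 3.2.** *The Pontryagin ring $H_*(\Omega)$ contains classes $w$ and $e$, of degrees $\nu$ and $\nu-n+1$, with these properties.*

(a) *If $h=1$, then $e=1$ and the $w^j$ form a basis. If $h\ge2$, the $w^j$ and $ew^j$ form a basis.*

(b) *Some $\eta\in H^*(\Omega)$ satisfies $\eta\cap ew^j=\pm w^j$ for all $j$.*

(c) *Let $\mathcal P_*\supset\Omega'$ be the space of paths that start at $o'$ and do not end at $o$. For $j\ge1$, the class $w^j$ is nonzero in $H_*(\mathcal P_*)$.*

*Proof.* (a) The cobar construction gives a multiplicative spectral sequence from $\operatorname{Ext}_H(\mathbb F,\mathbb F)$ to $H_*(\Omega)$. This Ext algebra is $\mathbb F[w]$ if $h=1$, and $\bigwedge(e)\otimes\mathbb F[w]$ if $h\ge2$. Its graded dimension equals that of $H_*(\Omega;\mathbb Q)$, so the spectral sequence collapses.

(b) If $h=1$, take $\eta=1$. Otherwise take $\eta$ dual to $e$. It is primitive for degree reasons, so capping with it is a derivation up to sign. Moreover $\eta\cap w\in H_{n-1}(\Omega)=0$.

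(c) Consider the Serre spectral sequence of $\mathcal P_*\to M\setminus\{o\}$. A differential into bidegree $(0,j\nu)$ must start in bidegree $(id,\,j\nu-id+1)$ with $1\le i<h$. For such $i$,
$$(j-1)\nu+d-1<j\nu-id+1<j\nu.$$
By (a), the fibre has no homology in this range. ∎

## 4. Uniform filling

The next proposition does not use the finiteness of the set of closed geodesics, only the cohomology of $M$.

**Proposition 4.1.** *There are $\kappa,C>0$ such that the following hold for all $m$ and $t>0$.*

(a) *A class in $H_m(\Lambda^t)$ that vanishes in $\Lambda$ vanishes in $\Lambda^{t+C}$.*

(b) *The map $H_m(\Lambda^t)\to H_m(\Lambda)$ is zero if $t<\kappa m-C$, and onto if $t>\kappa m+C$.*

*Proof.* In this proof, superscripts denote open *length* sublevels, which are empty for $t\le0$. This is harmless, because $\{E<t^2\}\subset\{\ell<t\}$ is a weak equivalence. Indeed, a compact family can be deformed to broken geodesics without increasing $\ell$ or $E$. One then moves the durations of the segments linearly until they are almost proportional to their lengths. The energy is convex in the durations, so this preserves $\{E<t^2\}$.

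The letter $C$ denotes constants independent of degrees and levels.

Let $V=(V^t)_{t\in\mathbb R}$ be a persistence module. We say that $V$ *dies above $\tau$ with delay $C$* if $V^t\to V^{t+C}$ is zero for all $t\ge\tau$. We define *dies below $\tau$* in the same way, with $t\le\tau$. Both properties pass to subquotients. They also pass to extensions and to interleaved modules, with controlled changes of the constants.

**Step 1: a finite cover.** Cover $M$ by finitely many small convex open sets $U_i$, with intersections $U_I$. The nerve is homotopy equivalent to $M$.

Let $\mathcal E\to M$ be either evaluation at $0$ on $\Lambda$, or the endpoint map on the paths starting at $o$. There are Mayer–Vietoris spectral sequences, natural in $t$,
$$\bigoplus_{|I|=i+1}H_q(\mathcal E^t|_{U_I})\Rightarrow H_{i+q}(\mathcal E^t),\qquad \bigoplus_{|I|=i+1}H_q(\mathcal E|_{U_I},\mathcal E^t|_{U_I})\Rightarrow H_{i+q}(\mathcal E,\mathcal E^t).\tag{1}$$
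For $U_I\neq\emptyset$, the inclusion of a fibre in $\mathcal E|_{U_I}$ is a homotopy equivalence, and each fibre is homotopy equivalent to $\Omega$. All the maps and homotopies involved append paths of bounded length.

**Step 2: a fixed degree.** Call a module *negligible* if it dies above some level with some delay. These modules form a Serre subcategory. We claim that each $V_q=(H_q(\Omega,\Omega^t))_t$ is negligible.

Use the second sequence in (1) for the paths starting at $o$. Its limit is negligible, since $\mathcal E$ and $\mathcal E^t$ are contractible for $t>0$. Modulo negligible modules, row $q$ is the chain complex of the nerve with a local system of coefficients with fibre $V_q$. This system is constant, because the nerve is simply connected. Hence $E^2_{0,q}\cong V_q$. If all lower rows are negligible, this term survives to the limit, so $V_q$ is negligible. The claim follows by induction on $q$.

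The exact sequence of the pair now gives constants $C_q$ such that, for all $t$,
$$\ker\big(H_q(\Omega^t)\to H_q(\Omega)\big)\text{ maps to zero in }H_q(\Omega^{t+C_q}).\tag{2}$$
The same holds for $X$ in place of $\Omega$.

**Step 3: an exchange identity.** Put
$$Z^t=\{(\gamma_1,\gamma_2)\in X\times Y:\ \ell(\gamma_1)+\ell(\gamma_2)<t\}.$$
Fix $\varepsilon<1/2$ smaller than both $\operatorname{dist}(o,o')$ and the injectivity radius.

On $W=\Omega^t\times\Omega'^{\,r}\times[0,1]^2$, consider the map
$$\operatorname{ev}(\gamma,\gamma',\tau,\tau')=(\gamma(\tau),\gamma'(\tau')).$$
Let $W_\varepsilon$ be the set where these two points are at distance less than $\varepsilon$. On it, let $g$ be the short geodesic from the first point to the second, and $\bar g$ its reverse. Define $S:W_\varepsilon\to Z^{t+r+1}$ by
$$S=\big(\gamma|_{[0,\tau]}*g*\gamma'|_{[\tau',1]},\ \ \gamma'|_{[0,\tau']}*\bar g*\gamma|_{[\tau,1]}\big).$$

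Let $W_0\subset W$ be the part over the four corners of the square. Its image under $\operatorname{ev}$ misses the diagonal. Excision and cap product with the pulled-back Thom class of the diagonal therefore give
$$H_q(W,W_0)\longrightarrow H_{q-n}(W_\varepsilon)\xrightarrow{\ S_*\ }H_{q-n}(Z^{t+r+1}).\tag{3}$$

Let $a\in H_m(\Omega^t)$ and $b\in H_{m'}(\Omega'^{\,r})$. Apply the same construction to $a\times[0,1]$ on the side $\tau'=0$, with $\gamma'$ the constant loop. Apply it also to $b\times[0,1]$ on the side $\tau=0$, with $\gamma$ constant. This defines
$$\operatorname{cut}a\in H_{m+1-n}(Z^{t+1}),\qquad \operatorname{cut}'b\in H_{m'+1-n}(Z^{r+1}).$$

The class $a\times b\times[\partial[0,1]^2]$ is zero. So the images under (3) of its four sides sum to zero. On each side, $\operatorname{ev}$ is independent of one of the two loops. Up to sign and reparametrization, the four images are therefore the following pushforwards.

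| Side | Class | Pushed forward by |
|---|---|---|
| $\tau'=0$ | $\operatorname{cut}a\times b$ | $(\gamma_1*\gamma',\ \gamma_2)$ |
| $\tau'=1$ | $\operatorname{cut}a\times b$ | $(\gamma_1,\ \gamma'*\gamma_2)$ |
| $\tau=0$ | $a\times\operatorname{cut}'b$ | $(\gamma_1,\ \gamma_2*\gamma)$ |
| $\tau=1$ | $a\times\operatorname{cut}'b$ | $(\gamma*\gamma_1,\ \gamma_2)$ |

Now fix a level $s$, a degree $k$, and a linear functional $\varphi$ on $H_k(Y,Y^s)$, extended by zero in other degrees. For each $v\le\infty$, the set $Z^v$ lies in the union of the open sets $X^{v-s}\times Y$ and $X\times Y^s$. Pass to the homology of this union relative to $X\times Y^s$. Excision and the Künneth formula give maps, natural in $v$,
$$\Phi:\ H_*(Z^v)\longrightarrow H_*(X^{v-s})\otimes H_*(Y,Y^s)\xrightarrow{\ 1\otimes\varphi\ }H_{*-k}(X^{v-s}).$$

Assume $m,m'>k$, and apply $\Phi$ with $v=t+r+1$ to the four terms. By naturality, the first becomes $\pm\Phi(\operatorname{cut}a)\cdot b$ and the fourth becomes $\pm a\cdot\Phi(\operatorname{cut}'b)$.

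For the second term, cover $Z^{t+1}$ by $X^{v-s}\times Y$ and $X\times Y^{s-r}$. Naturality shows that its second tensor factor lies in $b\cdot H_*(Y,Y^{s-r})$. That factor has degree at least $m'>k$, so $\varphi$ kills it. The third term vanishes in the same way, because $m>k$. We obtain
$$\Phi(\operatorname{cut}a)\cdot b=\pm\,a\cdot\Phi(\operatorname{cut}'b)\quad\text{in }H_*(X^{t+r-s+1}).\tag{4}$$

**Step 4: division by $w^j$.** Let $s_j$ be the infimum of the levels $t$ at which $w^j$ is represented in $\Omega^t$. Concatenation gives $s_{i+j}\le s_i+s_j$.

Fix $j\ge1$ and put $k=j\nu-n+1$. Then $H_k(Y)$ is spanned by $ew^{j-1}$. If this class is represented in $Y^s$, then so is $w^{j-1}$, by Lemma 3.2(b). In that case $s_j\le s+C$. So there is a constant $C_0$, independent of $j$, with two properties:

- For $s=s_j-C_0$, the line $H_k(Y)$ injects into $H_k(Y,Y^s)$.
- For $r=s_j+C_0$, some $b\in H_{j\nu}(\Omega'^{\,r})$ represents $w^j$.

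Use these $s$, $r$ and $b$, and choose $\varphi$ nonzero on the line $H_k(Y)$.

We claim that the projection of $\operatorname{cut}'b$ to $H_k(Y)$ is nonzero. Let $\mathcal P$ be the space of all paths starting at $o'$. The map $(\gamma',\tau')\mapsto\gamma'|_{[0,\tau']}$ sends $b\times[0,1]$ to a class $z\in H_{j\nu+1}(\mathcal P,\mathcal P_*)$. Its boundary is $\pm w^j$, so $z\ne0$ by Lemma 3.2(c). By naturality of the cap product, the Thom isomorphism $H_{j\nu+1}(\mathcal P,\mathcal P_*)\cong H_k(Y)$ sends $z$ to that projection, up to sign. This proves the claim.

Thus $\Phi(\operatorname{cut}'b)\in H_0(X^{2C_0+1})$ has nonzero augmentation. By (2) with $q=0$, it becomes a nonzero multiple of the class of a fixed path at a level independent of $j$.

Append the reverse of that path to both sides of (4). For $m\ge j\nu$, we find that the map induced by inclusion factors, up to a nonzero scalar, as
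$$H_m(\Omega^t)\xrightarrow{\ \Phi\circ\operatorname{cut}\ }H_{m-j\nu}(X^{t-s_j+C_0+1})\xrightarrow{\ \cdot\,b\ }H_m(\Omega^{t+C}).\tag{5}$$
Both arrows are natural in $t\le\infty$, and $C$ is independent of $j$, $m$ and $t$.

**Step 5: based loops.** Apply (5) to a representative of $w^{i+j}$. The middle class is nonzero in $H_{i\nu}(X)$, so $s_i\le s_{i+j}-s_j+C$. Hence $s_j$ is subadditive and $s_j-C$ is superadditive. By Fekete's lemma,
$$|s_j-\kappa j\nu|\le C$$
for some $\kappa\ge0$. Each $\Omega^t$ has the homology of a finite-dimensional manifold, so $s_j\to\infty$ and $\kappa>0$.

For $m\ge\nu$, use (5) with $j=\lfloor m/\nu\rfloor$. The middle group then has degree less than $\nu$. There are three consequences.

- If $t\le\kappa m-C$, the middle group is zero.
- If a class of $H_m(\Omega^t)$ vanishes in $\Omega$, its image in the middle group vanishes in $X$. By (2) and (5), the class dies after a delay independent of $m$ and $t$.
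- If $t\ge\kappa m+C$, then $H_m(\Omega^t)\to H_m(\Omega)$ is onto, by Lemma 3.2(a) and the bound on $s_j$.

The finitely many degrees $m<\nu$ are covered by Step 2 and the fact that $\Omega^t=\emptyset$ for $t\le0$. Using the exact sequence of the pair, we conclude, with a uniform delay, that
$$H_m(\Omega^\bullet)\text{ dies below }\kappa m-C,\qquad H_m(\Omega,\Omega^\bullet)\text{ dies above }\kappa m+C.\tag{6}$$

**Step 6: free loops.** Apply (1) with $\mathcal E=\Lambda$. There are finitely many columns, so (6) holds with $\Lambda$ in place of $\Omega$ and larger constants. This gives (b).

For (a), a class at a level $t\le\kappa m-C$ dies by the first half of (6). Otherwise, move it to the level $t'=\max(t,\kappa(m+1)+C)$, which exceeds $t$ by a bounded amount. There it is the boundary of a class in $H_{m+1}(\Lambda,\Lambda^{t'})$, and this class dies by the second half of (6). ∎

We return to energy sublevels and to the finiteness assumption.

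**Corollary 4.2.** *The total dimension of $\operatorname{coker}(H^*(\Lambda)\to H^*(\Lambda^t))$ is bounded over all regular $t$.*

*Proof.* The cokernel is dual to $\ker(H_*(\Lambda^t)\to H_*(\Lambda))$. By Proposition 4.1(a), this kernel is a quotient of $H_{*+1}(\Lambda^{t'},\Lambda^t)$ for any regular $t'\in[t+C,t+C+1]$. The interval $[t,t']$ contains a bounded number of points of $\Sigma$. Now apply (M3). ∎

## 5. The lacunary defect

For regular $t$, put
$$H_t=H^*(\Lambda^t),\qquad J_t=\operatorname{im}\big(H^A(\Lambda)\to H_t^A\big),\qquad Q_t=H_t^A/J_t.$$
The **lacunary defect** is $f(t)=\dim Q_t$. It is bounded, by Corollary 4.2.

Define $\hat H_t$, $\hat J_t$ and $\hat Q_t$ in the same way, using $H^*_{\mathbb T}$. They are finitely generated graded modules over $H^*(B\mathbb T)=\mathbb F[u]$. Such a module is free exactly when $u$ acts injectively on it. Let $\rho$ be the forgetful map from equivariant to ordinary cohomology.

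For any $\mathbb T$-pair, the Gysin sequence gives
$$0\to H^A_{\mathbb T}/uH^A_{\mathbb T}\xrightarrow{\ \rho\ }H^A\to\ker(u|H^B_{\mathbb T})\to0,\tag{7}$$
and likewise with $A$ and $B$ exchanged.

The fixed set of $G=\mathbb Z/p\subset\mathbb T$ in $\Lambda^{pt}$ consists of the $p$-fold iterates of loops in $\Lambda^t$. We identify it with $\Lambda^t$. Note that $t$ is regular whenever $pt$ is.

**Lemma 5.1.** *Restriction to fixed sets gives degree-preserving $\mathbb F[u]$-linear maps*
$$\psi:H^*_{\mathbb T}(\Lambda)\to H^*(\Lambda)[u],\qquad \psi:\hat H_{pt}\to H_t[u],$$
$$\psi:H^*_{\mathbb T}(\Lambda^{pt},\Lambda^{ps})\to H^*(\Lambda^t,\Lambda^s)[u].$$
*They commute with the maps induced by inclusions. The second becomes an isomorphism after inverting $u$. If $ps<pt$ is a crossing, the third commutes with $\pi$.*

*Proof.* For any $\mathbb T$-pair, the Borel construction for $G$ is a circle bundle over the one for $\mathbb T$. A generator $\theta\in H^1(BG)$ restricts to a generator on the fibre. By Leray–Hirsch,
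$$H_G^*=H^*_{\mathbb T}\oplus\theta H^*_{\mathbb T}.\tag{8}$$

Suppose $G$ acts trivially on the pair. Then $H_G^*=H^*\otimes H^*(BG)$. This maps onto $H^*$, and $\theta$ maps to zero. By (8), $\rho$ is onto, so $H^*_{\mathbb T}$ is free by (7). Consider the natural map
$$H^*_{\mathbb T}\to H^*\otimes H^*(BG)\to H^*\otimes H^{\rm even}(BG)=H^*[u].$$
It is $\mathbb F[u]$-linear and is an isomorphism modulo $u$, so it is an isomorphism. Define $\psi$ as restriction to the fixed set followed by this map.

By (M1), $H^q_G(\Lambda^{pt},(\Lambda^{pt})^G)=0$ for large $q$. By (8), the same holds for $H^q_{\mathbb T}$. This proves the assertion about inverting $u$.

Finally, iteration preserves the sign of a critical circle. So the fixed sets of the pairs in (M2) at level $p\lambda$ are the corresponding pairs at level $\lambda$. Hence $\psi\pi=\pi\psi$. ∎

**Proposition 5.2.** *If $pt$ is regular, then $f(pt)\ge f(t)$. If equality holds, then:*

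(i) *$\hat H_{pt}/\hat J_{pt}$ is free, and $\psi$ embeds it in $(H_t/J_t)[u]$;*

(ii) *$\hat Q_{pt}$ has rank $f(t)$, and $\rho:\hat Q_{pt}\to Q_{pt}$ is onto.*

*Proof.* Lacunarity, Lemma 3.1(b), gives $\rho(\hat J_{pt})=J_{pt}$. So (7) yields an exact sequence
$$0\to\hat Q_{pt}/u\hat Q_{pt}\to Q_{pt}\to\ker(u|\hat H^B_{pt})\to0.$$
By naturality, $\psi(\hat J_{pt})\subset J_t[u]$. The induced map $\hat Q_{pt}\to Q_t[u]$ is onto after inverting $u$. Therefore
$$f(pt)=\dim\hat Q_{pt}/u\hat Q_{pt}+\dim\ker(u|\hat H^B_{pt})\ \ge\ \operatorname{rank}\hat Q_{pt}\ \ge\ f(t).$$

Suppose equality holds. Then $\hat H^B_{pt}$ and $\hat Q_{pt}$ are free, and (ii) follows. The maps $\hat Q_{pt}\to Q_t[u]$ and $\hat H^B_{pt}\to H_t^B[u]$ are isomorphisms after inverting $u$. Their sources are free, so they are injective. Since $\hat H_{pt}/\hat J_{pt}=\hat Q_{pt}\oplus\hat H^B_{pt}$, this proves (i). ∎

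The function $f$ is bounded, integer-valued, and locally constant on the regular numbers. Choose a compact interval $I_0$ of positive length, consisting of regular numbers, on which $f$ equals its maximum $f_{\max}$. Choose its endpoints outside the countable set $\mathbb Q\cdot\Sigma$.

The **windows** $I_k=p^kI_0$ have regular endpoints, and their lengths tend to infinity. By Proposition 5.2,
$$f(t)=f_{\max}\quad\text{for every regular }t\in I_k\text{ and every }k\ge0.\tag{9}$$

## 6. The two orientations contribute separately

For a crossing $s<t$, put
$$L=H^*(\Lambda^t,\Lambda^s),\qquad N=\ker(L\to H_t/J_t).$$
The space $L$ splits according to orientation, by (M2). In general the subspace $N$ need not respect this splitting. We show that it does inside a window.

The map $J_t\to J_s$ is onto. So the long exact sequence of $(\Lambda^t,\Lambda^s)$ gives exact sequences of $\mathbb F[\sigma]$-modules. For $m\equiv n-1\pmod2$,
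$$0\to L^m/N^m\to Q_t^m\to Q_s^m\to N^{m+1}\to0.\tag{10}$$
For $m\equiv n\pmod2$,
$$0\to L^m/N^m\to H_t^m\to H_s^m\to N^{m+1}\to J_t^{m+1}\to J_s^{m+1}\to0.\tag{11}$$

**Proposition 6.1.** *For every crossing contained in a window, $\pi N\subset N$. Consequently $N^m$ and $L^m/N^m$ are free $\mathbb F[\sigma]$-modules for all $m$.*

*Proof.* We use induction on the index $k$ of the window. For $k=0$ we have $L=0$.

Let $s<t$ be a crossing in $I_k$ with $k\ge1$. Then $s/p<t/p$ is a crossing in $I_{k-1}$. Denote its groups by $L'$ and $N'$. Put
$$\hat L=H^*_{\mathbb T}(\Lambda^t,\Lambda^s),\qquad \hat N=\ker(\hat L\to\hat H_t/\hat J_t).$$
By (9), the equality case of Proposition 5.2 applies at both $s$ and $t$.

By the injectivity in Proposition 5.2(i), $\hat N$ is the preimage of $N'[u]$ under $\psi:\hat L\to L'[u]$. By induction $N'$ is $\pi$-invariant, and $\psi$ commutes with $\pi$. Hence $\hat N$ is $\pi$-invariant. Since $\rho$ also commutes with $\pi$, it suffices to prove
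$$\rho(\hat N)=N.$$
The inclusion $\rho(\hat N)\subset N$ is clear.

*The $B$-part.* The equivariant version of (10) is
$$0\to\hat L^A/\hat N^A\to\hat Q_t\to\hat Q_s\to\hat N^B\to0.\tag{12}$$
The maps $\hat Q_s\to Q_s$ and $Q_s\to N^B$ are onto. Hence $\rho(\hat N^B)=N^B$.

*The $A$-part.* The module $\hat L/\hat N$ embeds in the free module $\hat H_t/\hat J_t$, so it is free. Thus $\hat N$ is a direct summand of $\hat L$ that contains all the torsion. Put $\delta=\dim\ker(u|\hat L^B)$, the number of cyclic torsion summands of $\hat L^B$. By (7),
$$\dim\rho(\hat N^B)=\operatorname{rank}\hat N^B+\delta,\qquad \dim L^A/\rho(\hat N^A)=\operatorname{rank}(\hat L^A/\hat N^A)+\delta.$$

Both $\hat Q_s$ and $\hat Q_t$ have rank $f_{\max}$. By (12), the two right-hand sides are equal. Both $Q_s$ and $Q_t$ have dimension $f_{\max}$. By (10), $\dim L^A/N^A=\dim N^B$. Combining these facts,
$$\dim L^A/N^A=\dim N^B=\dim\rho(\hat N^B)=\dim L^A/\rho(\hat N^A).$$
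So $\rho(\hat N^A)=N^A$, which completes the induction.

Finally, $N$ is $\sigma$-invariant and $\sigma\pi\sigma=1-\pi$. Thus $N^m$ and $L^m/N^m$ both have the form $V\oplus\sigma V$, and are free. ∎

## 7. Proof of the theorem

Write $I_k=[t_1,t_2]$. By Corollary 4.2, the restrictions from $\Lambda$ to $\Lambda^{t_1}$ and to $\Lambda^{t_2}$ are onto in all but a bounded number of degrees. The integers $m$ with
$$t_1+C<\kappa m,\qquad \kappa(m+2)<t_2-C$$
form an interval whose length tends to infinity with $k$.

Fix a residue class modulo any fixed integer. By Proposition 4.1(b), for large $k$ we can choose a large $m$ in that class such that
$$H^q_{t_1}=0\quad\text{and}\quad H^q(\Lambda)\xrightarrow{\ \cong\ }H^q_{t_2}\qquad(q=m,\ m+1,\ m+2).\tag{13}$$
Subdivide $[t_1,t_2]$ into finitely many crossings.

### Dimension at least four

Here $p$ is odd. Choose $m\equiv d\pmod D$ satisfying (13). Then $m\equiv n\pmod2$.

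Take signatures in (11). By Proposition 6.1, the terms $L^m/N^m$ and $N^{m+1}$ contribute zero. Hence
$$\operatorname{sg}H_t^m-\operatorname{sg}J_t^{m+1}$$
is unchanged across every crossing in the window.

By (13), its value at $t_1$ is $0$, and its value at $t_2$ is $\operatorname{sg}H^m(\Lambda)-\operatorname{sg}H^{m+1}(\Lambda)$. This contradicts Lemma 3.1(c).

### Dimension three

Here $p=2$. Write $H_\sigma^*$ for Borel cohomology with respect to reversal, and let $\vartheta$ generate $H^1_\sigma(\mathrm{pt})$. We use the exact sequence
$$\cdots\to H^q\xrightarrow{\operatorname{tr}}H_\sigma^q\xrightarrow{\ \vartheta\ }H_\sigma^{q+1}\xrightarrow{\operatorname{res}}H^{q+1}\xrightarrow{\operatorname{tr}}\cdots,\tag{14}$$
in which $\operatorname{res}\circ\operatorname{tr}=1+\sigma$.

**Lemma 7.1.** *For $m=4j-2$ with $j\ge1$, there is $\xi\in H^m_\sigma(\Lambda)$ such that $\vartheta^3\xi=0$ and $\operatorname{res}\xi$ generates $H^m(\Lambda)\cong\mathbb F_2$.*

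*Proof.* A homotopy equivalence $M\simeq S^3$ induces an equivariant homotopy equivalence of loop spaces. We may therefore compute with the round metric on $S^3$.

Its $j$-th critical manifold is the unit tangent bundle $S^3\times S^2$. It is non-degenerate of index $4j-2$, and $\sigma$ acts antipodally on the factor $S^2$. Let $Y_j$ be a sublevel just below it. The Thom isomorphism gives
$$H_\sigma^*(Y_{j+1},Y_j)\cong H^{*-m}(S^3\times\mathbb RP^2),$$
and $\vartheta^3$ acts as zero on this group.

All later indices are at least $m+4$. So the restriction $H^q_\sigma(\Lambda,Y_j)\to H^q_\sigma(Y_{j+1},Y_j)$ is bijective for $q=m$ and injective for $q=m+3$. The Thom class therefore extends to a class on $(\Lambda,Y_j)$ that is killed by $\vartheta^3$. Let $\xi$ be its image in $H_\sigma^m(\Lambda)$.

The underlying ordinary class generates $H^m(\Lambda,Y_j)$. The cohomology of $Y_j$ lies in degrees $0$, $3$ and $4i-2+\{0,2,3,5\}$ with $1\le i<j$. Hence $H^m(Y_j)=0$, and $H^m(\Lambda,Y_j)\to H^m(\Lambda)$ is onto. ∎

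Choose $m\equiv2\pmod4$ satisfying (13). Take $\xi$ from Lemma 7.1, and let $\xi_t$ be its restriction to $\Lambda^t$.

By (13) and (14), multiplication by $\vartheta^3$ is injective on $H^m_\sigma(\Lambda^{t_1})$. So $\xi_{t_1}=0$. By (13), $\xi_{t_2}\ne0$. Hence some crossing $s<t$ in the window has $\xi_s=0$ and $\xi_t\ne0$.

We first describe $H_t^m$. Over $\mathbb F_2[\sigma]$, projective modules are free. We have $Q^m_{t_1}=0$. By (10) and Proposition 6.1, freeness of $Q^m$ persists across every crossing in the window. Therefore
$$H_t^m=J_t^m\oplus V$$
with $V$ free. Here $J_t^m$ is spanned by $\operatorname{res}\xi_t$, and $\sigma$ acts trivially on it.

Since $\xi_s=0$, the class $\xi_t$ comes from $H^m_\sigma(\Lambda^t,\Lambda^s)$. The ordinary cohomology of this pair is a free $\mathbb F_2[\sigma]$-module, by (M2). Its Borel spectral sequence is thus concentrated in one column, and $\operatorname{res}$ is injective for the pair. By (14), $\operatorname{tr}$ is onto for the pair. Hence
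$$\xi_t=\operatorname{tr}(y_0+y_1)\qquad\text{for some }y_0\in J_t^m,\ y_1\in V.$$

Applying $\operatorname{res}$ gives
$$(1+\sigma)y_1=\operatorname{res}\xi_t\in V\cap J_t^m=0.$$
Since $V$ is free, $y_1$ lies in $(1+\sigma)V$, and so in the image of $\operatorname{res}$. The class $y_0$ lies in that image too. But $\operatorname{tr}\circ\operatorname{res}=0$ by (14), so $\xi_t=0$. This is a contradiction.

The finiteness assumption is therefore false in every dimension $n\ge3$, and the theorem follows. ∎

## References

[AM] M. Abreu, L. Macarini, *Periodic orbits of non-degenerate lacunary contact forms on prequantization bundles*, arXiv preprint, June 2024.

[Ba] V. Bangert, *On the existence of closed geodesics on two-spheres*, Internat. J. Math. 4 (1993).

[BL] V. Bangert, Y. Long, *The existence of two closed geodesics on every Finsler 2-sphere*, Math. Ann. 346 (2010).

[BMW] J. Block, F. Manin, S. Weinberger, *Persistent homology of function spaces*, arXiv:2505.16907.

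[CDZ] Z. Chen, S. Deng, H. Zhang, *Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces*, arXiv:2610.21054.

[CGG] E. Çineli, V. Ginzburg, B. Gürel, *Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures*, arXiv:2410.13093.

[COS] K. Cieliebak, A. Oancea, E. Shelukhin, *Resonances and string point invertibility for compact rank one symmetric spaces*, arXiv:2608.04691.

[DMMS] G. De Philippis, M. Marini, M. Mazzucchelli, S. Suhr, *Closed geodesics on reversible Finsler 2-spheres*, J. Fixed Point Theory Appl. 24 (2022).

[Fr] J. Franks, *Geodesics on $S^2$ and periodic points of annulus homeomorphisms*, Invent. Math. 108 (1992).

[GH] M. Goresky, N. Hingston, *Loop products and closed geodesics*, Duke Math. J. 150 (2009).

[GM] D. Gromoll, W. Meyer, *Periodic geodesics on compact Riemannian manifolds*, J. Differential Geom. 3 (1969).

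[Hi] N. Hingston, *On the growth of the number of closed geodesics on the two-sphere*, Internat. Math. Res. Notices (1993).

[HR] N. Hingston, H.-B. Rademacher, *Resonance for loop homology of spheres*, J. Differential Geom. 93 (2013).

[Ma] H.-H. Matthias, *Zwei Verallgemeinerungen eines Satzes von Gromoll und Meyer*, Bonner Math. Schriften 126 (1980).

[Nd] B. Ndombol, *On the closed geodesics problem*, arXiv:2602.18926.

[NR] A. Nabutovsky, R. Rotman, *Length of geodesics and quantitative Morse theory on loop spaces*, Geom. Funct. Anal. 23 (2013).

[OAI] OpenAI, *Infinitely many closed geodesic images on every Riemannian sphere*, preprint, 24 September 2026, github.com/openai/math.

[Ra1] H.-B. Rademacher, *Morse-Theorie und geschlossene Geodätische*, Bonner Math. Schriften 229 (1992).

[Ra2] H.-B. Rademacher, *On a generic property of geodesic flows*, Math. Ann. 298 (1994).

[Sh] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).

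[VB] M. Vigué-Poirrier, D. Burghelea, *A model for cyclic homology and algebraic K-theory of 1-connected topological spaces*, J. Differential Geom. 22 (1985).

[VS] M. Vigué-Poirrier, D. Sullivan, *The homology theory of the closed geodesic problem*, J. Differential Geom. 11 (1976).

[Zi] W. Ziller, *Geometry of the Katok examples*, Ergodic Theory Dynam. Systems 3 (1983).
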